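# Caustics below $C^4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lazutkin's theorem provides a smooth convex billiard table with a family of caustics of positive measure near its boundary. We prove it for all tables of positive curvature whose boundary has $r>7/2$ derivatives in $L^2$. This includes all $C^4$ tables, whereas six derivatives were required so far. We also show that the theorem fails for every $r<7/2$.

&nbsp;

A billiard ball moves along straight lines in a convex plane domain and is reflected elastically at its boundary. A convex curve inside the table is a *caustic* if a trajectory tangent to it is again tangent to it after each reflection. Lazutkin [10] proved that a sufficiently smooth table of positive curvature has many caustics near its boundary. In particular, such a billiard is not ergodic.

Our question is how many derivatives this takes. We describe the table by its support function $h(\psi)=\sum_k\hat h_ke^{ik\psi}$, where $\psi$ is the direction of the outer normal. The radius of curvature is $\rho=h+h''$, and a $C^m$ boundary of positive curvature has a $C^m$ support function. Smoothness is measured by the norms
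$$
\|h\|_r^2=\sum_k(1+|k|)^{2r}|\hat h_k|^2 .
$$

**Caustic Theorem.** *Suppose that $\rho>0$ and $\|h\|_r<\infty$ for some $r>7/2$. Then the table has a family of $C^2$ caustics of positive curvature accumulating at its boundary. On each of them the billiard map is $C^1$-conjugate to an irrational rotation. Among the chords meeting the boundary at an angle less than $t$, the proportion of those tangent to one of these caustics tends to $1$ as $t\to0$.*

Proportions refer to the invariant area in phase space. The exponent $7/2$ cannot be lowered.

**Cusp Theorem.** *For every $r<7/2$ there is a table with continuous positive curvature and $\|h\|_r<\infty$ which has no caustic near its boundary. More precisely, no chord leaving a certain boundary point at a sufficiently small angle lies on a homotopically nontrivial invariant circle.*

Lazutkin's proof required 553 derivatives. R. Douady [6] reduced this number to six, which to our knowledge is the best result so far, and the conjecture that four suffice is attributed to him. The Caustic Theorem confirms this conjecture and goes beyond it. For instance, $h$ may have singularities like $|\psi|^{3+\varepsilon}$.

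On the negative side, there are no caustics near the boundary if the curvature vanishes somewhere (Mather [12]) or jumps (Hubacher [9]). Halpern [7] found a table of positive curvature and unbounded third derivative with an orbit that converges to the boundary. Our two theorems close the gap in the Sobolev scale, except for $r=7/2$ itself. In the Hölder scale they leave the range $3\le r\le7/2$ open.

Four derivatives are a natural barrier. The billiard map of a $C^4$ table is a $C^3$ twist map, and by Herman [8] an invariant circle with *prescribed* rotation number can be destroyed by perturbations that are small in $C^{3-\varepsilon}$. See [3] for more degrees of freedom, and [2] for sets of tori of positive measure above this threshold. On the other hand, Chirikov's heuristic overlap criterion [4] suggests that *most* rotation numbers need less. For billiards there is a further obstacle. The twist degenerates at the boundary, and the usual normalizing coordinates are built from the curvature, which costs derivatives.

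Our starting point is an idea of Pöschel [13], developed for vector fields on a torus with a fixed frequency. By an estimate of Rüssmann [14], a *mean square* bound on the perturbation controls the solution of the small divisor equation in the $\ell^1$-norm of its Fourier coefficients. Moreover, mean square bounds survive changes of coordinates. We exploit the fact that they can also be averaged over the rotation number, which gains half a derivative. This step is in the spirit of spectral averaging [5].

The iteration combines Moser's analytic smoothing with a Lagrangian scheme akin to that of Levi and Moser [11]. The loss at the boundary is avoided by using the Lazutkin coordinate of a smoothed table, with the smoothing adapted to the angle of reflection. The Cusp Theorem is proved in the last section, which is independent of the others.

## 1. Coordinates

An oriented line is given by the direction $\varphi$ of its normal and its signed distance $p$ from the origin. We use the generating function of Bialy and Mironov [1], which is linear in $h$:
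$$
S_h(\varphi_1,\varphi_2)=2h(\psi)\sin\alpha,\qquad \psi=\frac{\varphi_1+\varphi_2}2,\quad \alpha=\frac{\varphi_2-\varphi_1}2 .
$$
Indeed, the two lines through the boundary point with normal $\psi$ that make an angle $\alpha$ with the boundary have
$$
p_{1}=h\cos\alpha-h'\sin\alpha=-\partial_1S_h,\qquad p_{2}=h\cos\alpha+h'\sin\alpha=\partial_2S_h .
$$
The twist is $\partial_1\partial_2S_h=\frac12\rho(\psi)\sin\alpha$.

Circle maps are identified with their lifts. A circle homeomorphism $G$ with $0<G-\mathrm{id}<2\pi$ defines an invariant graph $p=-\partial_1S_h(\varphi,G\varphi)$ whenever
$$
\partial_2S_h(G^{-1}\varphi,\varphi)+\partial_1S_h(\varphi,G\varphi)=0. \tag{1}
$$
We seek solutions conjugate to a rotation $R_\omega\colon\theta\mapsto\theta+\omega$ with $\omega\in[y,2y]$, where $y$ is small.

Lowering $r$, we may assume that $r=7/2+2\delta$ with $0<\delta<1/4$. We fix $\eta>0$ sufficiently small compared with $\delta$, and define for $\nu\ge0$
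$$
K_{\nu+1}=K_\nu^{1+\eta},\qquad K_2=\frac1y,\qquad s_\nu=\frac1{K_\nu},\qquad d_\nu=\frac1{K_{\nu+2}^{2}} .
$$
The constants in $\lesssim$ and $O(\cdot)$ may depend on the table, $r$ and $\eta$, but not on $y$ or $\nu$. The symbol $o(1)$ refers to $y\to0$, uniformly in $\nu$. We write $K^{a+}$ for $K^{a+c\eta}$ with some absolute constant $c$. A quantity is *negligible* at step $\nu$ if it is $O(K_\nu^{-m})$ for every $m$.

Let $h_\nu$ be the Fourier series of $h$ truncated at order $K_\nu$, and $\rho_\nu=h_\nu+h_\nu''$. By Cauchy–Schwarz,
$$
\sum_k|k|^3|\hat h_k|\lesssim1,\qquad \sum_{|k|\le K}k^4|\hat h_k|\lesssim K^{1-2\delta},\qquad \sum_{|k|>K}|\hat h_k|\lesssim K^{-3-2\delta}. \tag{2}
$$
In particular $h\in C^3$, and $\rho_0=\rho+o(1)$ is positive.

The Lazutkin coordinate $x$ of the table $h_0$ is given by $\varphi=\Lambda(x)$, where
$$
\Lambda'=\kappa\,\rho_0(\Lambda)^{-1/3},\qquad \Lambda(0)=0,
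$$
and $\kappa$ is the mean value of $\rho_0^{1/3}$. By (2), on any strip of width $O(s_0)$ we have $|\rho_0'|\lesssim1$ and $|\rho_0''|\lesssim K_0^{1-2\delta}$. So $\Lambda$ is analytic on $|\operatorname{Im}x|\le20s_0$, with
$$
\operatorname{Re}\Lambda'\gtrsim1,\qquad |\Lambda'|+|\Lambda''|\lesssim1,\qquad |\Lambda'''|\lesssim K_0^{1-2\delta}. \tag{3}
$$

We normalize the generating functions by setting
$$
T_\nu(x_1,x_2)=-\frac4{\kappa^3y}\Big(S_{h_\nu}(\Lambda x_1,\Lambda x_2)-\int_{\Lambda x_1}^{\Lambda x_2}h_0\Big).
$$
The integral does not affect equation (1). With $\tau=x_2-x_1$, we consider $T_\nu$ on
$$
U_\nu\colon\quad |\operatorname{Im}x_1|,\,|\operatorname{Im}x_2|\le20s_\nu,\quad |\tau|\le4y .
$$

**Lemma 1.** *On $U_0$ and $U_\nu$, respectively,*
$$
T_0=\frac{\tau^3}{6y}+O(K_0^{-3-2\delta}),\qquad \partial_1\partial_2T_\nu=-\frac\tau y+o(1).
$$
*On $U_{\nu+1}$ the difference $P_\nu=T_{\nu+1}-T_\nu$ satisfies*
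$$
|P_\nu|\lesssim K_\nu^{-3-2\delta},\qquad |DP_\nu|\lesssim K_\nu^{-2-2\delta+}.
$$

*Proof.* Two integrations by parts give
$$
S_{h_0}-\int_{\varphi_1}^{\varphi_2}h_0=-\int_0^\alpha\big(\rho_0(\psi+t)+\rho_0(\psi-t)\big)\big(1-\cos(\alpha-t)\big)\,dt ,
$$
which equals $-\rho_0(\psi)\alpha^3/3+O(y^5K_0^{1-2\delta})$. With $\xi=(x_1+x_2)/2$, it follows from (3) that
$$
\psi=\Lambda(\xi)+O(y^2),\qquad 2\alpha=\Lambda'(\xi)\tau+O(y^3K_0^{1-2\delta}).
$$
Since $\rho_0(\Lambda)\Lambda'^3=\kappa^3$ and $y\le1/K_0$, the first claim follows.

The second follows in the same way from
$$
\partial_1\partial_2T_\nu=-\frac{2}{\kappa^3y}\,\rho_\nu(\psi)\sin\alpha\;\Lambda'(x_1)\Lambda'(x_2),
$$
because $\rho_\nu-\rho_0=o(1)$ on strips of width $O(s_\nu)$. Finally,
$$
P_\nu=-\frac{8\sin\alpha}{\kappa^3y}\,(h_{\nu+1}-h_\nu)(\psi). \tag{4}
$$
The first factor is bounded, and the second is estimated by (2). A derivative costs at most a factor $K_{\nu+1}+1/y\lesssim K_\nu^{1+}$. ∎

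## 2. Small Divisors and Averages

The small divisors are $\lambda_k(\omega)=e^{ik\omega}-1$. We write $\|\cdot\|$ for the normalized $L^2$-norm on the circle and $f_k$ for the Fourier coefficients of $f$. The first lemma is Rüssmann's observation [14] that only few divisors are small.

**Lemma 2.** *If $\omega$ is real and $|\lambda_k|\ge1/\Omega$ for $0<|k|\le K$, then, summing over these $k$,*
$$
\sum\frac{|f_k|}{|\lambda_k|}\lesssim\Omega\,\|f\|,\qquad\quad 
\sum\frac{|f_k|}{|\lambda_k|}\lesssim(\Omega\log2K)^{1/2}\Big(\sum\frac{|f_k|^2}{|\lambda_k|}\Big)^{1/2}.
$$

*Proof.* The points $e^{ik\omega}$ with $0\le k\le K$ have mutual distance at least $1/\Omega$. So the $j$-th smallest divisor is $\gtrsim j/\Omega$. Hence $\sum|\lambda_k|^{-2}\lesssim\Omega^2$ and $\sum|\lambda_k|^{-1}\lesssim\Omega\log2K$. Now apply Cauchy–Schwarz. ∎

The first estimate is the one used in [13]. The second loses only $\Omega^{1/2}$, provided the last sum is not much larger than $\|f\|^2$. For a fixed $f$ this holds for most $\omega$, by integration. Our $f$, however, will be composed with a conjugacy whose dependence on $\omega$ is rough. The next lemma therefore assumes Lipschitz dependence only for the conjugated maps.

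**Lemma 3.** *Given $\eta>0$ and $C_0\ge1$, there are $M$ and $C$ with the following property. Let $N\ge2$, and let $\Gamma$ be a measurable subset of an interval of length $\ell$. For $\omega\in\Gamma$ let $u_\omega$ be a circle diffeomorphism and $F_\omega\in L^2$, both measurable in $\omega$, and put $g_\omega=u_\omega R_\omega u_\omega^{-1}$. Suppose that*
$$
|u_\omega'-1|\le\frac1M,\qquad |g_\omega-g_{\omega_0}-(\omega-\omega_0)|\le\frac{|\omega-\omega_0|}M,
$$
$$
\|F_\omega\|\le1,\qquad \|F_\omega-F_{\omega_0}\|\le N|\omega-\omega_0|+N^{-2}
$$
*for all $\omega,\omega_0\in\Gamma$. Suppose also that the Fourier coefficients $f_k(\omega)$ of $f_\omega=F_\omega\circ u_\omega$ vanish unless $N/C_0\le|k|\le C_0N$. Then*
$$
\int_\Gamma\sum_k\frac{|f_k(\omega)|^2}{|\lambda_k(\omega)|+N^{-2}}\,d\omega\le CN^\eta\Big(\ell+\frac1N\Big).
$$

*Proof.* In this proof implied constants depend only on $C_0$, and $M\ge10$ is an integer. Minimizing mode by mode shows that
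$$
A(f,\omega,\varepsilon):=\sum_k\frac{\varepsilon\,|f_k|^2}{\varepsilon^2+|\lambda_k(\omega)|^2}
=\min_{v\in L^2}\Big(\varepsilon\|v\|^2+\frac1\varepsilon\|f-(v\circ R_\omega-v)\|^2\Big).
$$
Let $\varepsilon_i=M^{-i}$ for $0\le i\le m$, where $m$ is the first index with $\varepsilon_m\le N^{-2}$. Take nested partitions $\mathcal J_i$ of the real line into intervals of length $\varepsilon_i/N$, and set
$$
\Phi_i=\sum_{J\in\mathcal J_i,\;J\cap\Gamma\ne\emptyset}|J|\sup_{\omega\in J\cap\Gamma}A(f_\omega,\omega,\varepsilon_i).
$$
Clearly $\Phi_0\lesssim\ell+1/N$. We claim that
$$
\Phi_{i+1}\lesssim\Phi_i+M(\ell+1/N),\qquad i<m. \tag{5}
$$

Fix $J\in\mathcal J_i$ and $\omega_0\in J\cap\Gamma$, and write $u=u_{\omega_0}$ and $\varepsilon=\varepsilon_{i+1}$. For $\omega\in J\cap\Gamma$ let $\tilde g=u^{-1}g_\omega u$. Since $u^{-1}g_{\omega_0}u=R_{\omega_0}$, the hypotheses give
$$
|\tilde g-R_\omega|\lesssim|J|/M=\varepsilon/N,\qquad 1/2\le\tilde g'\le2 .
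$$
Let $v$ be the minimizer for $A(f_{\omega_0},\omega,\varepsilon)$. It has degree at most $C_0N$. Interpolating linearly between $R_\omega$ and $\tilde g$, we get
$$
\|v\circ\tilde g-v\circ R_\omega\|\lesssim\frac\varepsilon N\|v'\|\lesssim\varepsilon\|v\| .
$$
Now use $\tilde v=v\circ u^{-1}u_\omega$ as a test function for $A(f_\omega,\omega,\varepsilon)$. We have
$$
f_\omega-(\tilde v\circ R_\omega-\tilde v)=\big(F_\omega\circ u-(v\circ\tilde g-v)\big)\circ u^{-1}u_\omega
$$
and $\|F_\omega-F_{\omega_0}\|\le2\varepsilon_i$. The changes of variables alter $L^2$-norms by bounded factors, so
$$
A(f_\omega,\omega,\varepsilon)\lesssim A(f_{\omega_0},\omega,\varepsilon)+M .
$$

On the right the function is frozen, and $\omega$ enters only through the divisors. On an interval of $\mathcal J_{i+1}$ these vary by at most $C_0\varepsilon$, so the supremum of the right hand side is comparable to its mean value there. Hence (5) follows once we know that, for $N/C_0\le|k|\le C_0N$,
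$$
\int_J\frac{\varepsilon\,d\omega}{\varepsilon^2+|\lambda_k(\omega)|^2}\lesssim\frac{|J|\,\varepsilon_i}{\varepsilon_i^2+|\lambda_k(\omega_0)|^2}.
$$
If $|\lambda_k(\omega_0)|\ge2C_0\varepsilon_i$, this holds because $|\lambda_k|\ge|\lambda_k(\omega_0)|/2$ on $J$. Otherwise the right side is $\gtrsim1/N$. The left side is $\lesssim1/N$, since $J$ meets a bounded number of periods of $\lambda_k$, and each contributes $O(1/|k|)$. This proves (5).

It follows that $\Phi_i\lesssim C_1^iM(\ell+1/N)$ with some $C_1\ge2$ that depends only on $C_0$. Choose $M$ so large that $C_1\le M^{\eta/2}$. As $M^m\le MN^2$, we get
$$
\sum_{i\le m}\Phi_i\lesssim M^{1+\eta/2}N^\eta(\ell+1/N).
$$
It remains to note that for $|\lambda|\le2$,
$$
\frac1{|\lambda|+N^{-2}}\lesssim M\sum_{i\le m}\frac{\varepsilon_i}{\varepsilon_i^2+|\lambda|^2}. \qquad∎
$$

The assumption on the Fourier coefficients will be met after a cut off.

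**Lemma 4.** *Let $\Psi$ be a real analytic circle map and $q$ a periodic function, both analytic on $|\operatorname{Im}\theta|\le s$, with $|q|\le C$ and $1/C\le\operatorname{Re}\Psi'\le C$ there. Let $H$ contain only modes $N<|l|\le2N$. Then, with $C_0=4C$ and some $c=c(C)>0$, the function $f=q\cdot H\circ\Psi$ satisfies*
$$
|f_k|\le Ce^{-cs(N+|k|)}\sum_l|H_l|\qquad\text{unless}\quad N/C_0\le|k|\le C_0N .
$$

*Proof.* Consider the mean value of $q\,e^{i(l\Psi-k\theta)}$ with $l>0$. For $k\le N/C_0$, shifting the contour to $\operatorname{Im}\theta=s$ gives the bound $Ce^{-s(l/C-k)}$. For $k\ge C_0N$, shifting it to $\operatorname{Im}\theta=-s$ gives $Ce^{-s(k-Cl)}$. Negative $l$ are symmetric. ∎

## 3. Plan of the Proof and Step Lemma

Given a circle diffeomorphism $u$, consider
$$
L(\theta_1,\theta_2)=T_\nu(u\theta_1,u\theta_2)+V(\theta_1)-V(\theta_2)+\text{const},
$$
where $V'$ is periodic. We call the added terms a *gauge*. They may depend analytically on $\omega$, and they do not affect (1). To any such $L$ we associate
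$$
e(\theta)=L(\theta,\theta+\omega),\qquad b(\theta)=\partial_2L(\theta-\omega,\theta),\qquad a=-\partial_1\partial_2L .
$$
Then
$$
\partial_2L(\theta-\omega,\theta)+\partial_1L(\theta,\theta+\omega)=e'(\theta)+b(\theta)-b(\theta+\omega), \tag{6}
$$
so our aim is to make $e$ and $b$ vanish.

At scale $K$ a Newton step improves matters if $e\ll K^{-4}$ and $b\ll K^{-2}$. The next piece $P_\nu$ of the table respects the second bound, but not the first. In Section 4 we use Lemma 3 to show that for most $\omega$ it respects both in a suitable gauge. The Newton step is as follows, where $\nabla w(\theta)=w(\theta)-w(\theta-\omega)$.

**Step Lemma.** *Let $\nu\ge1$, $K=K_\nu$ and $s=s_{\nu+1}$. Suppose that $\omega_*\in[y,2y]$ satisfies*
$$
|\lambda_k(\omega_*)|\ge1/K_{\nu+3},\qquad 0<|k|\le K_{\nu+2}. \tag{7}
$$
*Let $L$ be invariant under simultaneous shifts of $\theta_1,\theta_2$ by $2\pi$, and real analytic on*
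$$
|\operatorname{Im}\theta_1|,\,|\operatorname{Im}\theta_2|<6s,\qquad|\theta_2-\theta_1|<3y,\qquad|\omega-\omega_*|<3d_{\nu+1},
$$
*with $|a-(\theta_2-\theta_1)/y|\le1/10$. Suppose that on $|\operatorname{Im}\theta|\le5s$,*
$$
|e|\lesssim K^{-4-\delta},\qquad|b|\lesssim K^{-2-\delta}.
$$
*If $y$ is small, then there is a map $\chi=\mathrm{id}+w$, real analytic in $\theta$ and $\omega$, with $w$ periodic and*
$$
|w|\le K_{\nu+1}^{-1-\delta/2},\qquad|\nabla w|\le K_{\nu+1}^{-2-\delta/2}\qquad\text{on }|\operatorname{Im}\theta|\le2s,
$$
*such that $L(\chi\theta_1,\chi\theta_2)$ satisfies, in a suitable gauge,*
$$
|e_+|\le K_{\nu+1}^{-4-\delta},\qquad|b_+|\le K_{\nu+1}^{-2-\delta}\qquad\text{on }|\operatorname{Im}\theta|\le s .
$$

*Proof.* By the choice of $d_{\nu+1}$ we have $|\lambda_k(\omega)|\ge|\lambda_k(\omega_*)|/2$ for the $k$ in (7). Let $\Pi$ denote the projection onto these modes.

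Suppose $f$ is analytic and bounded by $1$ on the strip of width $(j+1)s$. Then $f-f_0-\Pi f$ is negligible on the strip of width $js$, because $sK_{\nu+2}=K_{\nu+1}^\eta$. Moreover, $\sum|f_k|^2e^{2js|k|}\lesssim1$ by Parseval. So by the first estimate of Lemma 2, the zero mean solutions of
$$
v(\theta+\omega)-v(\theta)=\Pi f\qquad\text{and}\qquad\nabla v=\Pi f
$$
satisfy $|v|\lesssim K^{1+}$ and $|v'|\lesssim K^{2+}$ on the smaller strip.

First solve $V(\theta+\omega)-V(\theta)=\Pi e$. Add $V(\theta_1)-V(\theta_2)$ to $L$ and subtract the mean value of $e$. This replaces $b$ by $b-V'$. Keeping the old names, on the strip of width $4s$ we now have a negligible $e$, and
$$
|b|\lesssim\beta:=K^{-2-\delta+}.
$$

Next let $a_0(\theta)=a(\theta-\omega,\theta)$. The function $1/a_0$ is bounded, and its real part is bounded below by a positive constant. So there is a number $c=O(\beta)$ for which $(c-b)/a_0$ has mean value zero. Solving
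$$
\nabla w=\Pi\,\frac{c-b}{a_0},
$$
we obtain on the strip of width $3s$ that $b-c+a_0\nabla w$ is negligible and
$$
|\nabla w|\lesssim\beta,\qquad|w|\lesssim K^{1+}\beta .
$$
As $\eta$ is small compared with $\delta$, this implies the stated bounds for $w$.

Put $L_+=L(\chi\theta_1,\chi\theta_2)-c\,(\chi\theta_2-\chi\theta_1-\omega)$. From the identity
$$
\partial_2L(\theta_1,\theta_2)=b(\theta_2)+\int_{\theta_1}^{\theta_2-\omega}a(t,\theta_2)\,dt
$$
we get
$$
b_+(\theta)=\chi'(\theta)\Big(b(\chi\theta)-c+\int_{\chi(\theta-\omega)}^{\chi(\theta)-\omega}a(t,\chi\theta)\,dt\Big).
$$
The end points of this integral differ by $\nabla w(\theta)$. By Cauchy's estimate, $|b'|\lesssim K^{1+}\beta$ and $|Da|\lesssim1/s+1/y\lesssim K^{1+}$ at all points involved. So the bracket differs from $b-c+a_0\nabla w$ by $O(K^{1+}\beta\sup|w|)$, and
$$
|b_+|\lesssim K^{2+}\beta^2=K^{-2-2\delta+}.
$$
By the same identity,
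$$
e_+(\theta)=e(\chi\theta)+\int_{\chi(\theta)+\omega}^{\chi(\theta+\omega)}\big(\partial_2L(\chi\theta,t)-c\big)\,dt=O(\beta^2)=O(K^{-4-2\delta+}).
$$
For small $\eta$ and $y$ these bounds are better than required. ∎

## 4. Iteration

**Iterative Lemma.** *For small $y$ there are compact sets $[y,2y]=\Gamma_1\supset\Gamma_2\supset\cdots$ with*
$$
|\Gamma_\nu\setminus\Gamma_{\nu+1}|\lesssim yK_\nu^{-\eta}.
$$
*For $\nu\ge2$, the set $\Gamma_\nu$ consists of intervals of length $d_\nu$ at mutual distance at least $d_\nu K_\nu^{-\eta}$. For each component $J$ of $\Gamma_\nu$ there is a real analytic family $u_\nu$ of circle maps on*
$$
D_\nu\colon\quad|\operatorname{Im}\theta|<s_\nu,\quad\operatorname{dist}(\omega,J)<d_\nu
$$
*with the following properties.*

*(a) We have $u_1=\mathrm{id}$, and $u_\nu=u_{\nu-1}\circ(\mathrm{id}+w_\nu)$ for $\nu\ge2$. On $D_\nu$ with both radii doubled,*
$$
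|w_\nu|\le K_\nu^{-1-\delta/2},\qquad|\nabla w_\nu|\le K_\nu^{-2-\delta/2}.
$$

*(b) In a suitable gauge, $L_\nu=T_\nu(u_\nu\theta_1,u_\nu\theta_2)$ satisfies*
$$
|e|\le K_\nu^{-4-\delta},\qquad|b|\le K_\nu^{-2-\delta}\qquad\text{for }|\operatorname{Im}\theta|\le s_\nu/2 .
$$

*Proof.* **The start.** By Lemma 1, $T_1=\tau^3/6y+Q$ on $U_1$ with $|Q|\lesssim K_0^{-3-2\delta}$. The cubic term contributes constants to $e$ and $b$, which a gauge with linear $V$ removes. There remain $e=Q(\theta,\theta+\omega)$ and, by Cauchy's estimate, $|b|\lesssim K_0^{-3-2\delta}/y$.

Let $Bf(\theta)=f(\theta)-\int_0^1f(\theta+t\omega)\,dt$ and $m=\lceil2/\eta\rceil$. Each application of $B$ gains a factor $O(y/s_1)=O(K_1^{-\eta})$ if we give up $s_1/m$ of the width of the strip. Define $V$ by $\omega V'=\sum_{j<m}B^je$. Then
$$
V(\theta+\omega)-V(\theta)=e-B^me,\qquad|V'|\lesssim K_0^{-3-2\delta}/y .
$$
In this gauge $|e|\lesssim K_0^{-5}$ and $|b|\lesssim K_0^{-2-2\delta+}$, which proves (b) for $\nu=1$. We also put $u_0=\mathrm{id}$.

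**Consequences of (a).** Assume the lemma up to some $\nu\ge1$. By Cauchy's estimate, $|w_\mu'|\le K_\mu^{-\delta/2}$ and $|\partial_\omega w_\mu|\le K_\mu^{1-\delta/2+}$ on $D_\mu$ for $2\le\mu\le\nu$. Hence on $D_\nu$,
$$
u_\nu'=1+o(1),\qquad|\partial_\omega u_\nu|\le K_\nu . \tag{8}
$$
By reality, $\operatorname{Im}u_\nu=(1+o(1))\operatorname{Im}\theta+O(K_\nu|\operatorname{Im}\omega|)$. Since $K_\nu d_\nu=o(s_\nu)$, the map $g_\nu=u_\nu R_\omega u_\nu^{-1}$ is analytic on $|\operatorname{Im}x|\le s_\nu/2$.

For $\nu\ge2$ and $x=u_\nu(\theta)$, the values $g_\nu(x)$ and $g_{\nu-1}(x)$ are the images under $u_{\nu-1}$ of two points that differ by $\nabla w_\nu(\theta+\omega)$. Thus
$$
g_0=g_1=R_\omega,\qquad|g_\nu-g_{\nu-1}|\le2K_\nu^{-2-\delta/2}. \tag{9}
$$
So $g_\mu-g_{\mu-1}$ is Lipschitz in $\omega\in\Gamma_\mu$ with constant $O(K_\mu^{-\delta/2+})$. Within a component this is Cauchy's estimate, and between components it follows from their separation. Summing up, for $\mu\le\nu$ we get
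$$
|g_\mu(x,\omega)-g_\mu(x,\omega_0)-(\omega-\omega_0)|\le o(1)\,|\omega-\omega_0|,\qquad\omega,\omega_0\in\Gamma_\nu. \tag{10}
$$
Likewise, $|\partial_\omega g_\nu|\le2$ for complex $\omega$ within $d_\nu/2$ of the component under consideration.

**Choice of rotation numbers.** Let $K=K_\nu$. We examine $P_\nu$ along the *previous* approximation
$$
\bar u=u_{\nu-1},\qquad\bar g=g_{\nu-1},
$$
because its strip of analyticity is much wider than $1/K$.

Split $h_{\nu+1}-h_\nu$ into blocks $H^N$ with modes in $N<|k|\le2N$, where $N=K,2K,4K,\dots$ and $N<K_{\nu+1}$. Then $\|H^N\|\lesssim N^{-r}$. Let $P^N$ be the corresponding part of (4), and for $\omega\in\Gamma_\nu$ let
$$
F^N_\omega(x)=P^N(x,\bar g(x,\omega)).
$$
The map $x\mapsto\psi=(\Lambda x+\Lambda\bar gx)/2$ is a circle diffeomorphism with derivative bounded above and below. This remains true when $\bar g$ is interpolated linearly between two values of $\omega$. With (10) and $1/y\le N^{1+\eta}$ we therefore get
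$$
\|F_\omega^N\|\lesssim N^{-r},\qquad\|F_\omega^N-F_{\omega_0}^N\|\lesssim N^{1+\eta-r}|\omega-\omega_0| .
$$

By (3) and (8), Lemma 4 applies to $F^N_\omega\circ\bar u$ with $s=s_{\nu-1}/2$ and a constant $C_0$ that depends only on the table. Let $f^N$ be the part of this function with modes $N/C_0\le|k|\le C_0N$. Since $s_{\nu-1}N\ge K_{\nu-1}^\eta$, the remaining part is negligible, even on strips of width $O(s_{\nu+1})$.

Now divide $f^N\circ\bar u^{-1}$ by a large constant times $N^{\eta-r}$. By (8) and (10), the hypotheses of Lemma 3 then hold for small $y$, with $\ell=y$. As $1/N\le yN^\eta$, we obtain
$$
\int_{\Gamma_\nu}\sum_k\frac{|f^N_k|^2}{|\lambda_k|+N^{-2}}\,d\omega\lesssim yN^{4\eta-2r}.
$$

Call $\omega_*\in\Gamma_\nu$ *good* if it satisfies (7) and if, for every $N$, the integrand at $\omega_*$ is at most $N^{5\eta-2r}$. By Chebyshev's inequality the second condition excludes a set of measure $O(yK^{-\eta})$. Condition (7) can fail in $[y,2y]$ only for $|k|\gtrsim1/y$, and each such $k$ excludes measure $O(y/K_{\nu+3})$. This again adds up to $O(yK^{-\eta})$.

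Fill each component of $\Gamma_\nu$, as far as possible, with closed intervals of length $d_{\nu+1}$ separated by gaps of length $d_{\nu+1}K_{\nu+1}^{-\eta}$. Let $\Gamma_{\nu+1}$ be the union of those intervals that contain a good point. Then $|\Gamma_\nu\setminus\Gamma_{\nu+1}|\lesssim yK^{-\eta}$.

**The step.** Fix a component of $\Gamma_{\nu+1}$ and a good point $\omega_*$ in it. From now on $\bar u$, $\bar g$ and $f^N$ are frozen at $\omega_*$. Let
$$
v=\sum_N\sum_k\frac{f_k^N}{\lambda_k(\omega_*)}\,e^{ik\theta}.
$$
This is a real trigonometric polynomial of degree $O(K_{\nu+1})$, and its divisors are at least $1/K_{\nu+3}\ge N^{-2}$. So the second estimate of Lemma 2 gives
$$
\sum_k|v_k|\lesssim K^{1/2-r+}=K^{-3-2\delta+}.
$$
The same bound holds for $v$ on strips of width $O(s_{\nu+1})$.

Put $W=v\circ\bar u^{-1}$ and
$$
\tilde P(x_1,x_2)=P_\nu(x_1,x_2)+W(x_1)-W(x_2).
$$
By construction $\tilde P(x,\bar gx)$ is negligible. By Lemma 1 and the bound for $v$,
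$$
|D\tilde P|\lesssim K^{-2-2\delta+}\qquad\text{on }U_{\nu+1}.
$$

Let $|\omega-\omega_*|<3d_{\nu+1}$. By (8), $u_\nu$ maps the domain of the Step Lemma into the part of $U_{\nu+1}$ where $|\operatorname{Im}x_1|,|\operatorname{Im}x_2|<7s_{\nu+1}$. By (9) and the bound for $\partial_\omega g_\nu$, we have $|g_\nu(x,\omega)-\bar g(x)|\lesssim K^{-2}$ there. Hence
$$
|\tilde P(x,g_\nu(x,\omega))|\lesssim K^{-4-2\delta+}.
$$
It follows that $L=L_\nu+\tilde P(u_\nu\theta_1,u_\nu\theta_2)$ satisfies $|e|\lesssim K^{-4-\delta}$ and $|b|\lesssim K^{-2-\delta}$.

Up to a gauge, $L$ equals $T_{\nu+1}(u_\nu\theta_1,u_\nu\theta_2)$. So $a=(\theta_2-\theta_1)/y+o(1)$ by Lemma 1 and (8). The Step Lemma now provides $w_{\nu+1}$, together with (a) and (b) for $\nu+1$. ∎

## 5. Convergence

The set $\Gamma=\bigcap\Gamma_\nu$ fills $[y,2y]$ up to measure $o(y)$. Let $\omega\in\Gamma$. By (7) and the choice of $d_\nu$, the rotation $R_\omega$ is irrational.

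On the real line we have $|u_\nu''|\lesssim K_\nu$. So by (a) and (8), the $u_\nu$ converge in $C^1$ to a diffeomorphism $u$. By (9) and Cauchy's estimate, the $g_\nu$ converge in $C^2$ to $g=uR_\omega u^{-1}$, and
$$
|g-R_\omega|=o(y),\qquad\|g-R_\omega\|_{C^2}=o(1).
$$
By (b), the right hand side of (6) tends to zero as $\nu\to\infty$. Since $h_\nu\to h$ in $C^3$, the map $G=\Lambda g\Lambda^{-1}$ solves (1). Thus the graph of
$$
p(\varphi)=h(\varphi+\alpha)\cos\alpha-h'(\varphi+\alpha)\sin\alpha,\qquad\alpha=\frac{G(\varphi)-\varphi}2>0,
$$
is invariant, and the billiard map on it is $C^1$-conjugate to $R_\omega$.

We check that its lines envelop a convex curve. By (3), $\Lambda'\circ g-\Lambda'=O(y)$ and $\Lambda''\circ g-\Lambda''=O(yK_0)=o(1)$. Differentiating $G\circ\Lambda=\Lambda\circ g$ twice, we find that $\|\alpha\|_{C^2}=o(1)$. As $h\in C^3$, it follows that $\|p-h\|_{C^2}=o(1)$, and so
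$$
p+p''=\rho+o(1)>0 .
$$
Therefore $p$ is the support function of a $C^2$ curve of positive curvature. Its tangent lines cross the boundary transversally, so $p<h$ and the curve lies inside the table. This is the desired caustic.

Finally, (10) passes to the limit. Fix $\varphi$, and let $\sigma(\varphi)$ be the limit of $\kappa\rho_0(\varphi)^{-1/3}$ as $y\to0$. On $\Gamma$, the function $\omega\mapsto G(\varphi)-\varphi$ equals $(1+o(1))\sigma\omega$, and all its difference quotients are $(1+o(1))\sigma$. So its values fill $[\sigma y,2\sigma y]$ up to measure $o(y)$, uniformly in $\varphi$.

Now let $y$ run through all small powers of $1/2$. For each $\varphi$, the angles $\alpha<t$ not realized by one of our caustics then have measure $o(t)$. The invariant area is $\rho(\psi)\sin\alpha\,d\varphi\,d\alpha$. So the exceptional chords have area $o(t^2)$, out of a total of order $t^2$. This proves the Caustic Theorem.

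## 6. A Cusp

The proof of the Cusp Theorem combines the mirror equation, as in Mather's theorem [12], with an identity of Wojtkowski [15]. In this section $s$ denotes arc length, and the letters $a$, $b$, $d$ are used afresh.

Choose $0<\beta<1$ with $r<5/2+\beta$. Take a table whose radius of curvature is positive, smooth away from the point $z_0$ with $s=\psi=0$, and given by
$$
\rho=1-|s|^\beta,\qquad|s|\le s_0 .
$$
For small $s_0$ this arc can be closed up by choosing the rest of $\rho$ so that $\int\rho\,e^{i\psi}d\psi=0$. The derivatives of order $j=1,2$ of $\rho$ with respect to $\psi$ are $O(|\psi|^{\beta-j})$. So its Fourier coefficients are $O(|k|^{-1-\beta})$, and $\|h\|_r<\infty$.

Consider an orbit $(z_n)$ through $z_0$ with angles $\alpha_n$, where $\alpha_0$ is small. Let $\rho_n$ be the radius of curvature at $z_n$, and put
$$
\ell_n=|z_{n+1}-z_n|,\qquad d_n=\rho_n\sin\alpha_n,\qquad\Delta_n=d_n+d_{n+1}-\ell_n .
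$$
The arc is symmetric, so we may assume that the orbit moves towards increasing $s$. Let $z_1,\dots,z_m$ be its points in $0<s\le s_0$ before it first leaves this arc.

**Lemma 5.** *We have $m\gtrsim1/\alpha_0$, and $d_n\lesssim\alpha_0$ for $0\le n\le m$. Moreover, $\Delta_n\ge0$ for $0\le n<m$, and $\Delta_0\gtrsim\alpha_0^{1+\beta}$.*

*Proof.* Let $\varphi$ be the normal direction of the $n$-th chord. Computing the height of the arc over this chord from both ends gives
$$
\int_0^{\alpha_n}\rho(\varphi-t)\sin t\,dt=\int_0^{\alpha_{n+1}}\rho(\varphi+t)\sin t\,dt ,
$$
with $\rho$ regarded as a function of $\psi$. So consecutive angles are comparable. For $n<m$ the radius decreases along the arc, whence
$$
\rho_{n+1}(1-\cos\alpha_{n+1})\le\rho_n(1-\cos\alpha_n).
$$
Thus $\alpha_n\lesssim\alpha_0$ for $n\le m+1$, which proves the first two claims.

Let $H(s)\ge0$ be the distance of the arc from the chord, and let $t(s)\in[-\alpha_n,\alpha_{n+1}]$ be the angle between its tangent and the chord. With primes denoting $d/ds$, we have $t'=1/\rho$ and $H'=-\sin t$. Integrating by parts twice,
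$$
\ell_n=\int\rho\,d(\sin t)=d_n+d_{n+1}-\int H\rho''\,ds .
$$
The boundary term $H\rho'$ vanishes also at $s=0$, where it is $O(s^\beta)$. So $\Delta_n=\int H\rho''ds$ with $\rho''=\beta(1-\beta)s^{\beta-2}>0$. The first arc has length comparable to $\alpha_0$, and $H\gtrsim\alpha_0^2$ on its middle third. This gives the bound for $\Delta_0$. ∎

Now suppose the orbit lies on a homotopically nontrivial invariant circle. The billiard map is a $C^1$ twist map. By Birkhoff's theorem, see [8], the circle is a Lipschitz graph over the boundary, on which the map preserves order.

Approach our orbit from one side by other orbits on this graph, normalize the initial displacement, and pass to a subsequence. We obtain a nontrivial Jacobi field whose displacements along the boundary are all nonnegative. They are in fact positive, since they satisfy a three term recurrence whose outer coefficients have the same sign.

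The corresponding infinitesimal beam therefore focuses at an interior point of every chord. Let $a_n>0$ and $b_n>0$ be the distances from $z_n$ to the next and the previous focus. Then
$$
a_n+b_{n+1}=\ell_n,\qquad\frac1{a_n}+\frac1{b_n}=\frac2{d_n},
$$
the latter being the mirror equation. One of $a_0$ and $b_0$ is at least $d_0$. Reversing time and the sign of $s$ if necessary, we may assume that $a_0\ge d_0$.

With $c_n=d_n-b_n$ the two relations become
$$
c_{n+1}=(a_n-d_n)+\Delta_n,\qquad a_n-d_n=\frac{d_nc_n}{d_n-2c_n},
$$
where $d_n-2c_n>0$ because $a_n,b_n>0$. Hence $c_1\ge\Delta_0>0$, and by induction
$$
0<\frac1{c_{n+1}}\le\frac1{c_n}-\frac2{d_n},\qquad1\le n<m .
$$
Summing up and using Lemma 5, we arrive at
$$
\alpha_0^{-2}\lesssim\sum_{1\le n<m}\frac2{d_n}\le\frac1{\Delta_0}\lesssim\alpha_0^{-1-\beta}.
$$
Since $\beta<1$, this is impossible for small $\alpha_0$. The tangent lines of a caustic close to the boundary would form such an invariant circle, so the Cusp Theorem is proved.
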